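\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[left=3.3cm,right=3.3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cPH}{\mathcal{PH}}
\newcommand{\E}{\mathsf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\one}{\mathbf 1}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\begin{document}

\title[Stable ergodicity of symplectomorphisms]{Stable ergodicity is $C^1$-dense among partially hyperbolic symplectomorphisms}
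\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that stable ergodicity, with respect to $C^2$-small perturbations, is $C^1$-dense among partially hyperbolic symplectomorphisms. Inside a $C^1$-open and dense set it is $C^r$-dense for every $r\geq 2$. The center may have any dimension, and neither center bunching nor dynamical coherence is assumed. The proof deduces ergodicity from accessibility and an open condition at a single periodic orbit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ergodic theory of smooth conservative systems grew out of Hopf's work on geodesic flows in negative curvature \cite{Ho}. Anosov \cite{A} turned Hopf's argument into a theorem about all uniformly hyperbolic systems of class $C^2$. Hyperbolicity survives perturbation, so these systems are \emph{stably ergodic}: every conservative system sufficiently $C^2$-close to one of them is ergodic. Grayson, Pugh and Shub \cite{GPS} proved the same for the time-one map of the geodesic flow of a hyperbolic surface,  which is only partially hyperbolic. Their example led to the following conjecture.

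\begin{conj}[Pugh--Shub \cite{PS1,PS2}]\label{c1}
For $r\ge2$, stably ergodic diffeomorphisms are $C^r$-dense among the conservative partially hyperbolic ones.
\end{conj}

Pugh and Shub proposed to reach it in two steps, both concerning the possibility of joining points by paths in the strong stable and unstable leaves.

\begin{conj}\label{c2}
A conservative partially hyperbolic diffeomorphism of class $C^2$ which is accessible, or just essentially accessible, is ergodic.
\end{conj}

\begin{conj}\label{c3}
Stable accessibility is $C^r$-dense among partially hyperbolic diffeomorphisms.
\end{conj}

Burns and Wilkinson \cite{BW} proved Conjecture \ref{c2} under \emph{center bunching}, a uniform bound on the non-conformality of the derivative along the center. Conjecture \ref{c3} holds in the $C^1$ topology by Dolgopyat and Wilkinson \cite{DW}. In the $C^r$ topology it was proved for one-dimensional center in \cite{RHRHU}, for a class of strongly pinched systems by Leguil and Zhang \cite{LZ}, and for a class of strongly bunched systems with two-dimensional center by Leguil and Pi\~neyr\'ua \cite{LP}. In those three works ergodicity comes from \cite{BW}, hence from bunching.

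Without bunching, the main tool has been non-uniform hyperbolicity. Burns, Dolgopyat and Pesin \cite{BDP} treated accessible maps with negative center exponents. Avila, Crovisier and Wilkinson \cite{ACW} combined non-zero exponents with blenders to prove that stable ergodicity is $C^1$-dense among volume preserving partially hyperbolic diffeomorphisms. For two-dimensional center, a mechanism based on expansion on average has recently been given by Cooper \cite{C}.

Hamiltonian mechanics raises the same question for symplectomorphisms, where far fewer perturbations are allowed. To our knowledge, even $C^1$-density of stable ergodicity was open in this setting. Stable accessibility is $C^1$-dense \cite{DW}, but center bunching fails on open sets. For example, it fails near the product of a toral automorphism with eigenvalues $\Lambda^{\pm1}$ and an area preserving map having a fixed saddle with multiplier between $\Lambda^{1/2}$ and $\Lambda$. The route of \cite{ACW} is closed too: by a theorem of Bochi \cite{B}, the center exponents of a $C^1$-generic partially hyperbolic symplectomorphism vanish, for the splitting with smallest center. Avila, Bochi and Wilkinson \cite{ABW} used this vanishing to prove ergodicity on a residual set of $C^1$ symplectomorphisms. Their theorem provides neither smooth maps nor stability.

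In this article we prove that stable ergodicity is $C^1$-dense among partially hyperbolic symplectomorphisms, and that Conjecture \ref{c1} holds, for every $r\ge2$, inside a $C^1$-open and dense set of them. The main step is a new case of Conjecture \ref{c2}, in which the hypothesis added to accessibility concerns one periodic orbit and its strong invariant manifolds.

The scope of these results should be made clear. Stability is understood in the $C^2$ topology, as in \cite{GPS,PS1}. We also allow $C^1$-small perturbations with bounded $C^2$ norm, but we do not obtain the unrestricted $C^1$-stability of \cite{ACW}. Nor do we settle Conjecture \ref{c2} in general.

\section{Preliminaries}

\subsection{Partially hyperbolic diffeomorphisms}
Let $M$ be a closed connected manifold with a smooth volume $\Vol$. A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\ne0$, and a Riemannian metric such that
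\[
\|Df(v^s)\|<\min(1,\|Df(v^c)\|),\qquad \max(1,\|Df(v^c)\|)<\|Df(v^u)\|
\]
for all unit vectors $v^*\in E^*$ based at the same point. Anosov diffeomorphisms are included, with $E^c=0$. The strong bundles integrate to foliations $\cW^s$ and $\cW^u$, which depend continuously on $f$ in the $C^1$ topology \cite{HPS}. If $\omega$ is a symplectic form, we let $\Vol$ be its volume and write $\cPH^r(M,\omega)$ for the set of partially hyperbolic $C^r$ symplectomorphisms. Perturbations of symplectomorphisms are always symplectic.

\subsection{Holonomies and slides}\label{s.hol}
The following facts are classical \cite{BP,PSW,P}. Each partially hyperbolic diffeomorphism has a $C^1$-neighbourhood $\cU$, and an exponent $\theta\in(0,1)$, such that for every $f\in\cU$ of class $C^2$:
\begin{itemize}
\item[(H1)] the bundles $E^s,E^u$ and the local holonomies of $\cW^s,\cW^u$ are $\theta$-H\"older;
\item[(H2)] a local holonomy $h\colon D\to D'$ between uniformly transverse discs is absolutely continuous, and
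\[
|\log\operatorname{Jac}h(z)|\le C\big(d(z,h(z))+d(T_zD,T_{h(z)}D')\big).
\]
\end{itemize}
The constants may depend on $f$. The bound in (H2) is read off the usual infinite product for the Jacobian: $Df$ is Lipschitz, and the iterates of the two points and of the two tangent planes approach each other exponentially fast.

Consider a $C^2$ chart in which the local stable leaves are graphs over the first factor $\R^{\dim E^s}$. For a small vector $v$ in this factor, the \emph{stable slide} $\sigma_v$ moves each point along its stable leaf so as to add $v$ to its first coordinate. It is a local homeomorphism. By (H1), (H2) and Fubini's theorem, $\sigma_v^{\pm1}$ are $\theta$-H\"older and have Jacobian $1+O(|v|)$. Unstable slides are defined in the same way. After shrinking $\cU$, we fix $\varepsilon_0>0$ such that, for all $f\in\cU$, any two points at distance at most $\varepsilon_0$ in a strong leaf are related by a slide.

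A measurable set $A$ is \emph{essentially $s$-saturated} if it agrees, up to a null set, with a union of stable leaves. It is \emph{bi-essentially saturated} if it is essentially $s$-saturated and essentially $u$-saturated.

\begin{lemma}\label{l.ibp}
Let $f$ be $C^2$, let $A$ be essentially $s$-saturated, and let $\phi=\one_A$. Then $\phi\circ\sigma_v=\phi$ almost everywhere. If $X_v(z)$ is the vector of $E^s(z)$ with first component $v$, then for every $C^1$ function $\Psi$ with compact support in the chart,
\[
\Big|\int\phi\,X_v\Psi\,dz\Big|\le C|v|\int|\Psi|\,dz .
\]
\end{lemma}

\begin{proof}
Slides preserve leaves and null sets, which gives the first claim. Hence $\int\phi\Psi\,dz=\int\phi\,(\Psi\circ\sigma_{tv})(1+O(t|v|))\,dz$. Subtract the left side, divide by $t$ and let $t\to0$.
\end{proof}

\subsection{Accessibility}
The map $f$ is \emph{accessible} if any two points are joined by a concatenation of arcs, called legs, each contained in a leaf of $\cW^s$ or $\cW^u$. We say that $f\in\cU$ is \emph{$k$-accessible} if $k$ legs of length at most $\varepsilon_0$ always suffice.

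\begin{lemma}\label{l.k}
Every accessible $f\in\cU$ is $k$-accessible for some $k$. For each $k$, the $k$-accessible maps form a $C^1$-closed subset of $\cU$.
\end{lemma}

\begin{proof}
Fix $z_0$. The set $A_j$ of points reached from $z_0$ with at most $j$ such legs is compact, so some $A_j$ has interior. Slides are open maps, so by accessibility every point is interior to some $A_{j'}$. The first claim follows by compactness. The second follows from the continuity of the foliations in $f$.
\end{proof}

If $f$ is $C^2$ and preserves volume, every set in its Pinsker algebra is bi-essentially saturated (\cite{BP}, see also \cite{BW}). So if all bi-essentially saturated sets have zero or full volume, then $f$ has the \emph{K-property}. In particular it is ergodic and mixing.

\subsection{Weak periodic points}
Let $p$ be a periodic point of period $\tau$. Put $F=f^\tau$, $L=DF(p)$ and $\E^*=E^*(p)$.

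\begin{defi}
Let $0<\kappa<1/100$. The point $p$ is \emph{$\kappa$-weak} if there are numbers $0<\mu<\kappa\lambda$ and an $L$-invariant splitting $\E^c=\E^-\oplus\E^+$ such that, with $\varsigma=\kappa\mu$:
\begin{enumerate}
\item the spectral radii of $L|\E^s$ and $L^{-1}|\E^u$ lie in $(e^{-\lambda-\varsigma},e^{-\lambda+\varsigma})$;
\item all eigenvalues of $L|\E^-$ and $L^{-1}|\E^+$ have modulus in $(e^{-\mu-\varsigma},e^{-\mu+\varsigma})$.
\end{enumerate}
\end{defi}

Such a point is hyperbolic, and the definition is $C^1$-open and symmetric under $f\mapsto f^{-1}$. Set
\[
b=e^{-\lambda+\varsigma},\qquad a=e^{-\lambda+\mu+2\varsigma},\qquad\text{so that } b<a<1 .
\]
Choose a Euclidean norm on $T_pM$ for which $\E^s,\E^-,\E^+,\E^u$ are orthogonal and
\[
\|L|\E^s\|,\ \|L^{-1}|\E^u\|<b,\qquad
\|L|\E^-\|,\ \|L^{-1}|\E^+\|<e^{-\mu+\varsigma},\qquad
\|L^{\pm1}|\E^c\|<e^{\mu+\varsigma}.
\]
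Let $\Pi^-$ be the projection onto $\E^-$. Let $\E^s_1\neq0$ be the invariant subspace of $\E^s$ corresponding to the eigenvalues of modulus greater than $e^{-\lambda-\varsigma}$. Then
\begin{equation}\label{e.slow}
b^{-j}|\xi|\le|L^{-j}\xi|\le Ce^{(\lambda+\varsigma)j}|\xi|\qquad(\xi\in\E^s_1,\ j\ge0).
\end{equation}

\subsection{Non-degeneracy}
Take a $C^2$ chart with values in $T_pM$, sending $p$ to $0$, with derivative the identity at $p$. For $z$ near $0$, the space $E^s(z)$ is the graph of a linear map $\Delta(z)\colon\E^s\to\E^c\oplus\E^u$, which we call its \emph{slope}. For $\|\Delta\|\le1$, let $\cG(z,\Delta)$ be the slope of the preimage under $DF(z)$ of the graph of $\Delta$. Then $\Delta(z)=\cG(z,\Delta(F(z)))$. Since $F$ is $C^2$,
\begin{equation}\label{e.G}
\cG(0,\Delta)=\cA\Delta:=L^{-1}\Delta L,\qquad \partial_z\cG=O(1),\qquad \partial_\Delta\cG=\cA+O(|z|),
\end{equation}
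and $\|\cA\|\le a$.

\begin{lemma}\label{l.w}
Let $f$ be $C^2$ and let $p$ be $\kappa$-weak. Let $q\in\cW^u(p)$, $q_j=F^{-j}(q)$ and $\xi\in\E^s_1$. There is a unique vector $w(q,\xi)\in\E^-$ such that, as $j\to+\infty$,
\begin{equation}\label{e.w}
\Delta(q_j)L^{-j}\xi=L^{-j}w(q,\xi)+O(e^{2\varsigma j}).
\end{equation}
Also $\|\Delta(q_j)\|=O(a^j)$. The vector $w(q,\xi)$ does not depend on the chart. It is continuous in $(q,\xi,f)$, when $f$ varies in a $C^2$-bounded set with the $C^1$ topology.
\end{lemma}

\begin{proof}
We have $|q_j|=O(b^j)$, so $\Delta(q_{j+1})=\cA\Delta(q_j)+O(b^j)$ by \eqref{e.G}. As $b<a$, this gives $\|\Delta(q_j)\|=O(a^j)$. By \eqref{e.slow}, the vectors $v_j=\Delta(q_j)L^{-j}\xi$ satisfy
\[
v_{j+1}=L^{-1}v_j+O(e^{2\varsigma j}).
\]
Since $L^{-1}$ contracts $\E^+\oplus\E^u$, the component of $v_j$ in this space is $O(e^{2\varsigma j})$. The sequence $L^j\Pi^-v_j$ has increments $O(e^{(3\varsigma-\mu)j})$, so it has a limit $w$. Moreover
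\[
|\Pi^-v_j-L^{-j}w|\le C\sum_{i\ge j}e^{(-\mu+\varsigma)(i-j)}e^{2\varsigma i}=O(e^{2\varsigma j}).
\]
Uniqueness holds because $|L^{-j}w|\ge e^{(\mu-\varsigma)j}|w|$ on $\E^-$. A change of chart alters $\Delta(q_j)$ by $O(b^j)$, which is absorbed by the error in \eqref{e.w}. Finally, each $L^j\Pi^-v_j$ is continuous in the data, and the convergence is locally uniform under a $C^2$ bound.
\end{proof}

\begin{defi}
A $\kappa$-weak point $p$ is \emph{non-degenerate} if the vectors $w(q,\xi)$ span $\E^-$, and the corresponding vectors for $f^{-1}$ span $\E^+$.
\end{defi}

Finitely many vectors suffice to check this. By Lemma \ref{l.w}, non-degeneracy persists under $C^1$-small perturbations with bounded $C^2$ norm.

A non-zero $w(q,\xi)$ prevents $E^s$ from being Lipschitz along $\cW^u(p)$ at $p$. Obstructions of this type go back to Anosov \cite{A} and were studied by Hasselblatt \cite{Ha}. They also measure the non-integrability of $E^s\oplus E^u$ at small scales, as in Dolgopyat \cite{D} and in the templates of Tsujii and Zhang \cite{TZ}.

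\section{Main results}

\begin{theoalph}\label{tA}
Let $(M,\omega)$ be a closed connected symplectic manifold. There is a $C^1$-open and dense subset $\cO$ of $\cPH^1(M,\omega)$ with the following property. For every $r\in\{2,3,\dots,\infty\}$, each $f\in\cO$ of class $C^r$ is a $C^r$-limit of stably ergodic symplectomorphisms $g$. In particular, stable ergodicity is $C^1$-dense in $\cPH^r(M,\omega)$.

More precisely, for every $R>0$, each of these maps $g$ has a $C^1$-neighbourhood in which every $C^2$ symplectomorphism of $C^2$ norm at most $R$ has the K-property.
\end{theoalph}

Theorem \ref{tA} rests on the following criterion, which involves no perturbation and no symplectic form.

\begin{theoalph}\label{tB}
Let $f$ be a volume preserving partially hyperbolic diffeomorphism of class $C^2$, with $\theta$ and $\varepsilon_0$ as in \S\ref{s.hol}. Suppose that $f$ is $k$-accessible and has a non-degenerate $\kappa$-weak periodic point, where
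\[
\kappa=\kappa(\theta,k):=\theta^{2k+3}/300 .
\]
Then every bi-essentially saturated set has zero or full volume. In particular $f$ has the K-property.
\end{theoalph}

The argument of \cite{BW} carries Lebesgue density points along stable and unstable leaves, and it needs the holonomies to distort small sets only mildly. Without bunching, they are merely H\"older, even between center directions. We let them distort, and recover the loss at $p$. Suppose that a bi-essentially saturated set $A$ and its complement both have positive volume. The steps are as follows.
\begin{enumerate}
\item Accessibility and H\"older continuity show that the $\delta$-neighbourhood of $p$ contains a ball of radius $\delta^Q$ almost filled by $A$, and another almost filled by its complement. The exponent $Q$ is large, but depends only on $\theta$ and $k$ (Section \ref{s.grain}).
\item Because the center of $p$ is weak, center points at distance $\delta$ from $p$ stay near $p$ for much longer than the strong directions need to cross the scales between $\delta$ and $\delta^Q$. Non-degeneracy then shows that, at each of these scales, the averages of $\one_A$ are almost translation invariant, with an error that is a positive power of $\delta$ (Section \ref{s.avg}).
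\item There are only $O(\log(1/\delta))$ dyadic scales to cross. So the two balls of step (1) have almost the same average, a contradiction (Section \ref{s.erg}).
\item For symplectomorphisms, weak periodic points can be created by $C^1$-small perturbations, and made non-degenerate by $C^r$-small ones (Section \ref{s.dens}).
\end{enumerate}

In Sections \ref{s.grain}--\ref{s.erg}, $f$ and $p$ are as in Theorem \ref{tB}, $A$ is bi-essentially saturated, $\phi=\one_A$, and
\[
Q=3\theta^{-2k-2},\qquad\text{so that}\quad \kappa=\frac{\theta}{100Q}.
\]

\section{Transport of density points}\label{s.grain}

\subsection{Coordinates}
Since $2(\mu+\varsigma)<\lambda-\varsigma$, the point $p$ has locally invariant manifolds of class $C^2$ tangent to $\E^s\oplus\E^c$ and to $\E^c\oplus\E^u$. They contain $\cW^s_{\rm loc}(p)$ and $\cW^u_{\rm loc}(p)$ respectively \cite{HPS}. Choose the $C^2$ chart $z=(z_s,z_c,z_u)$ so that these four manifolds lie in the corresponding coordinate subspaces. Their invariance and Taylor's formula give
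\begin{equation}\label{e.coord}
\begin{gathered}
|F(z)_s|\le(b+C|z|)\,|z_s|,\qquad |z_u|\le(b+C|z|)\,|F(z)_u|,\\
|F(z)_c|\le(e^{\mu+\varsigma}+C|z|)\,|z_c|+C|z_s||z_u|.
\end{gathered}
\end{equation}
Let $\Sigma=\{z_u=0\}$ and $d=\dim\Sigma$. We write $z=(x,z_u)$ with $x=(z_s,z_c)\in\Sigma$. Integrals are taken with respect to Lebesgue measure in the chart.

\subsection{The trace on $\Sigma$}
Let $A^u$ be a union of unstable leaves which agrees with $A$ up to a null set, and let $\phi_0$ be the restriction of $\one_{A^u}$ to $\Sigma$. It is measurable by (H2).

A \emph{$\rho$-test function} is a $C^1$ function $\psi$ on $\Sigma$, supported in a ball of radius $2\rho$, with $|\psi|\le C\rho^{-d}$ and $|D\psi|\le C\rho^{-d-1}$. For a smooth function $\vartheta$ supported in the unit ball of $T_pM$, we put
\[
\bar\vartheta(x)=\int\vartheta(x,t)\,dt,\qquad \bar\vartheta_{y,\rho}(x)=\rho^{-d}\,\bar\vartheta\big((x-y)/\rho\big).
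\]

\begin{lemma}\label{l.graph}
Let $\psi$ be a $\rho$-test function. Let $g$ be a $C^2$ map from the concentric ball of radius $3\rho$ to $\E^u$, with $|g|\le\eta$ and $\|Dg\|\le\eta$, where $\eta$ is small. Suppose that the unstable holonomy from the graph of $g$ to $\Sigma$ changes the coordinate $x$ by at most $\eta\rho$. Then
\[
\int\one_{A^u}(x,g(x))\,\psi(x)\,dx=\int\phi_0\psi\,dx+O(\eta).
\]
\end{lemma}

\begin{proof}
Let $H$ be this holonomy, read in the coordinate $x$. Its image contains the support of $\psi$, its Jacobian is $1+O(\eta)$, and $\one_{A^u}(x,g(x))=\phi_0(H(x))$. Change variables and use $|\psi\circ H-\psi|\le C\eta\rho^{-d}$.
\end{proof}

Within distance $O(\delta)$ of $0$, the unstable leaves make an angle $O(\delta^\theta)$ with $\E^u$. Applying the lemma to constant maps $g$ and using Fubini's theorem, we get
\begin{equation}\label{e.thick}
\int\phi(y+\rho z)\,\vartheta(z)\,dz=\int\phi_0\,\bar\vartheta_{y,\rho}\,dx+O(\delta^\theta)\qquad(y\in\Sigma,\ |y|\le\delta,\ \rho\le\delta).
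\end{equation}

\subsection{Balls of polynomial size}
The next lemma is the only place where the proof of Theorem \ref{tB} uses accessibility.

\begin{lemma}\label{l.grain}
Suppose that $\Vol(A)>0$, $\vartheta\ge0$ and $\int\vartheta=1$. For all small $\delta$ there is $x_0\in\Sigma$ with $|x_0|\le\delta/2$ and
\[
\int\phi_0\,\bar\vartheta_{x_0,\delta^Q}\,dx\ge\frac9{10}.
\]
\end{lemma}

\begin{proof}
Let $z_0$ be a Lebesgue density point of $A$. Some composition of at most $k$ slides takes $z_0$ to $p$. Follow it by the map $z\mapsto(\pi(z),z_u)$, where $\pi$ is the projection to $\Sigma$ along local unstable leaves. We obtain a homeomorphism $H$ from a neighbourhood of $z_0$ onto a neighbourhood of $0$. Both $H$ and $H^{-1}$ have bounded Jacobian and are $\beta$-H\"older, with $\beta=\theta^{k+1}$. The function $\tilde\phi(x,t)=\phi_0(x)$ equals $\phi\circ H^{-1}$ almost everywhere.

Let $B'\subset B$ be the balls centered at $z_0$ of radii $\frac12\delta^{2/\beta}$ and $\delta^{2/\beta}$. Then $H(B)$ lies within $O(\delta^2)$ of $0$. Put $\rho=\delta^Q=\delta^{3/\beta^2}$. Since $\rho^\beta=o(\delta^{2/\beta})$, the $\rho$-neighbourhood of $H(B')$ is contained in $H(B)$. Therefore
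\[
\int_{H(B')}\int\big(1-\tilde\phi(z'+\rho z)\big)\vartheta(z)\,dz\,dz'
\le\int_{H(B)}(1-\tilde\phi)\le C\,\Vol(B\setminus A).
\]
The right side is $o(\Vol(B))$, and the measure of $H(B')$ is at least $\Vol(B)/C$. So the inner integral is at most $1/10$ at some point $z'=(x_0,t)$ of $H(B')$.
\end{proof}

\section{Averages near a weak periodic point}\label{s.avg}

Let $\delta$ be small, and set
\[
T=\log\frac1\delta,\qquad \epsilon=\frac\mu\lambda<\kappa,\qquad \ell=\delta^{\epsilon\theta/5},\qquad N=\Big\lceil\frac{4QT}\lambda\Big\rceil .
\]
The constants in this section do not depend on $\delta$, nor on the scale $\rho\in[\delta^Q,\delta]$. Our aim is the following estimate.

\begin{prop}\label{p.main}
Let $\vartheta$ be smooth and supported in the unit ball of $T_pM$. For all $y\in\E^c$ with $|y|\le\delta$, all $\rho\in[\delta^Q,\delta]$ and all unit vectors $\bar v\in T_pM$,
\[
\int\phi(y+\rho z)\,\partial_{\bar v}\vartheta(z)\,dz=O(T\ell^{1/2}).
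\]
\end{prop}

Note that $N\ell^\theta\to0$. Hence factors such as $(1+C\ell^\theta)^N$ are bounded, and we shall absorb them without comment. Since $\epsilon Q\le1/100$, we also have
\begin{equation}\label{e.N}
e^{(\mu+\varsigma)N}=O(\delta^{-1/20}),\qquad a^N=O(\delta^{3Q}).
\end{equation}
We work in the convex set
\[
\Omega=\{x\in\Sigma:\ |x_s|<3\ell,\ |x_c|<6\delta\}.
\]
For all the $\rho$-test functions below, the concentric ball of radius $3\rho$ is contained in $\Omega$.

\subsection{Reference vector fields}
Let $x\in\Omega$ and $x_j=F^j(x)$. By \eqref{e.coord} and \eqref{e.N}, for $0\le j\le N$ the point $x_j$ is in $\Sigma$, with
\[
|x_j|=O(\ell),\qquad |(x_j)_c|=O(\delta^{19/20}).
\]
Define slopes $\tilde\Delta_j(x)$ by $\tilde\Delta_N=0$ and $\tilde\Delta_j=\cG(x_j,\tilde\Delta_{j+1})$. They take values in $\E^c$, because $\Sigma$ is invariant. The invariance of the $\E^s$-axis gives $\cG(x,0)=O(|x_c|)$ on $\Sigma$. Hence $\|\tilde\Delta_j\|=O(\delta^{19/20})$, and $\tilde\Delta:=\tilde\Delta_0$ vanishes on that axis. Differentiating the recursion, we find
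\[
\|D\tilde\Delta\|\le C\sum_{j\ge0}a^je^{(\mu+\varsigma)j}\le C,\qquad\text{and so}\qquad\|\tilde\Delta(x)\|\le C|x_c|.
\]

For a unit vector $v\in\E^s$, let $\varphi^v_t$ be the flow on $\Omega$ of the $C^1$ vector field $\tilde X_v=v+\tilde\Delta v$. It adds $tv$ to $x_s$, changes $|x_c|$ by a factor $1+O(t)$, and satisfies $D\varphi^v_t=I+O(t)$. So if $\psi$ is a $\rho$-test function supported in $B(x_0,\rho)$ with $|x_0|\le\delta$, then $\psi\circ\varphi^v_{-t}$ is a $\rho$-test function for $|t|\le\ell$.

The true stable vector field is $X_v=v+\Delta v$. We will compare $X_v$ with $\tilde X_v$ on a thin slab lying above $\Omega$.

\subsection{Slabs}
Functions on $\Sigma$ are regarded as functions of $z=(x,z_u)$ that do not depend on $z_u$.

\begin{lemma}\label{l.slab}
Let $q'$ be a point of the $\E^u$-axis with $h:=|q'|+\delta^{1/2}=O(\delta^{\theta/5})$. Let $m$ be an integer with $3T/(4\lambda)\le m\le N$ and $hb^m=O(\ell\rho)$. There is a measure $\nu$ on $\Omega\times\E^u$, whose projection to $\Omega$ has bounded density, such that for all $\rho$-test functions $\psi$ and all unit vectors $v\in\E^s$:
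\begin{enumerate}
\item[(a)] $\int\phi\psi\,d\nu=\int\phi_0\psi\,dx+O(T\ell)$;
\item[(b)] $\int\phi\,X_v\psi\,d\nu=O(1)$;
\item[(c)] at each point $z=(x,z_u)$ of the support of $\nu$,
\[
\Delta(z)-\tilde\Delta(x)=\cA^m\Delta(q')+O\big(a^m(h+\delta^{\theta/2}+T\ell\,\|\Delta(q')\|)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\Omega$, iterate the disc through $x$ parallel to $\E^u$, cutting it down to the chart at each step. By invariance of the unstable cone, we obtain graphs of slope at most $1$ over a fixed ball of $\E^u$, passing through the points $x_j$. So for $|t-q'|\le\delta^{1/2}$ there is a unique point $z=(x,g_t(x))$ whose iterates $z_j=F^j(z)$, $0\le j\le m$, lie on these graphs and satisfy $(z_m)_u=t$. The map $(x,t)\mapsto z$ is a $C^2$ diffeomorphism onto its image, which we call the slab.

By \eqref{e.coord}, $|z_j-x_j|\le2|(z_j)_u|=O(h)$. Thus $|z_j|=O(\ell)$ and $DF(z_j)=L+O(\ell)$. Using \eqref{e.coord} again, together with \eqref{e.N} and $b^m\le\delta^{7/10}$, we obtain
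\[
|(z_j)_u|=O(hb^{m-j}),\qquad |(z_j)_s|=O(\ell b^j),\qquad |(z_j)_c|=O\big((\delta+Nb^m)\,\delta^{-1/20}\big).
\]
In particular
\begin{equation}\label{e.orbit}
|z_j-x_j|=O(hb^{m-j}),\qquad |z_m-q'|=O(\delta^{1/2}).
\end{equation}
Along such an orbit, the forward images of $\E^u$ and the backward images of $\E^s\oplus\E^c$ stay within angle $O(\ell)$ of these spaces. It follows that $\|Dg_t\|=O(\ell)$ and
\[
dz=|\det L|_{\E^u}|^{-m}\,(1+O(T\ell))\,dx\,dt .
\]

Let $\chi(t)=\chi_0((t-q')/\delta^{1/2})$, where $\chi_0\ge0$ is a fixed bump function supported in the open unit ball. Define $\nu$ on the slab by
\[
d\nu=|\det L|_{\E^u}|^{m}\,\frac{\chi(t)}{\int\chi}\,dz=(1+O(T\ell))\,dx\,\frac{\chi(t)\,dt}{\int\chi}.
\]
Its projection to $\Omega$ has bounded density.

(a) We have $|g_t|=O(hb^m)=O(\ell\rho)$. For almost every $t$, the functions $\phi$ and $\one_{A^u}$ agree almost everywhere on the graph of $g_t$. Apply Lemma \ref{l.graph} with $\eta=O(\ell)$ and integrate in $t$.

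(b) Apply Lemma \ref{l.ibp} to $\Psi=\psi(x)\chi(t)$, extended by zero outside the slab. Here $t=F^m(z)_u$. By (H1), $\|DF(z_j)|E^s\|\le b+O(\ell^\theta)$. Hence the derivative of $\chi(t)$ along $X_v$ is $O(b^m\delta^{-1/2})=O(1)$. After normalization, the term containing this derivative and the right side of Lemma \ref{l.ibp} are both $O(\int|\psi|\,dx)=O(1)$.

(c) Let $\Gamma_j=\Delta(z_j)-\tilde\Delta_j(x)$. By \eqref{e.G} and \eqref{e.orbit},
\[
\Gamma_j=(\cA+O(\ell))\,\Gamma_{j+1}+O(hb^{m-j}).
\]
Since $\|\cA\|\le a$ and $b<a$, this gives
\[
\Gamma_0=\cA^m\Gamma_m+O(T\ell\,a^m\|\Gamma_m\|)+O(ha^m).
\]
Finally, $\Gamma_m=\Delta(q')+O(\delta^{\theta/2})$ by (H1), \eqref{e.orbit} and the bound on $\tilde\Delta_m$.
\end{proof}

The slab with $q'=p$ shows that the reference flows almost preserve the trace.

\begin{lemma}\label{l.flow}
Let $\psi$ be a $\rho$-test function supported in $B(x_0,\rho)$, where $|x_0|\le\delta$. For unit vectors $v\in\E^s$ and $|t|\le\ell$,
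\[
\int\phi_0\,(\psi\circ\varphi^v_{-t})\,dx=\int\phi_0\psi\,dx+O(T\ell).
\]
\end{lemma}

\begin{proof}
Use Lemma \ref{l.slab} with $q'=0$ and $m=N$, which is allowed by \eqref{e.N}. By (c), $X_v-\tilde X_v=O(a^N)=O(\rho)$ on the support of $\nu$. Let $\psi_t=\psi\circ\varphi^v_{-t}$. By (b),
\[
\frac d{dt}\int\phi\psi_t\,d\nu=-\int\phi\,\tilde X_v\psi_t\,d\nu=O(1).
\]
Integrate in $t$, and apply (a) at both ends.
\end{proof}

\subsection{Proof of Proposition \ref{p.main}}
We first treat $\bar v\in\E^-$. Let $\psi=\bar\vartheta_{y,\rho}$, and put
\[
n=\Big\lceil\frac{\log(1/\rho)}{\lambda-\mu/2}\Big\rceil,\qquad
n_1=\Big\lfloor\frac{\theta T}{4\lambda}\Big\rfloor,\qquad m=n-n_1 .
\]
Then $T/\lambda\le n\le2QT/\lambda$, and $\rho$ is comparable to $e^{(-\lambda+\mu/2)n}$. The reason for this choice is that $\rho$ lies well between $b^n$ and $a^n$. Indeed, $e^{-\mu n}\le\delta^\epsilon$, so
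\begin{equation}\label{e.window}
b^n=O(\ell\rho),\qquad \rho=O(\ell^2a^n).
\end{equation}

\smallskip\noindent\emph{Step 1: the difference of the two vector fields.}
Fix $q\in\cW^u(p)$ and a unit vector $\xi\in\E^s_1$. Let $q'=F^{-n_1}(q)$, and let $h$ be as in Lemma \ref{l.slab}. By Lemma \ref{l.w} and the choice of $n_1$,
\[
h+\delta^{\theta/2}=O(b^{n_1})=O(\delta^{\theta/5}),\qquad \|\Delta(q')\|=O(a^{n_1}),\qquad e^{-(\mu-\varsigma)n_1}=O(\ell).
\]
In particular $hb^m=O(b^n)=O(\ell\rho)$, so Lemma \ref{l.slab} applies to $q'$ and $m$. Let $\nu$ be the measure it provides. The error in (c) is
\[
O(a^mb^{n_1}+T\ell a^n)=O(T\ell a^n).
\]
By \eqref{e.w},
\[
\big(\cA^m\Delta(q')\big)L^{-n}\xi=L^{-m}\Delta(q')L^{-n_1}\xi=L^{-n}w(q,\xi)+O\big(e^{(\mu+\varsigma)m+2\varsigma n_1}\big).
\]
Divide by $|L^{-n}\xi|\ge b^{-n}$. The error becomes $O(a^ne^{-(\mu-\varsigma)n_1})=O(\ell a^n)$. So with
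\[
v=\frac{L^{-n}\xi}{|L^{-n}\xi|},\qquad V=\frac{L^{-n}w(q,\xi)}{|L^{-n}\xi|}\in\E^-,\qquad |V|=O(a^n),
\]
we have
\begin{equation}\label{e.diff}
X_v=\tilde X_v+V+O(T\ell a^n)\qquad\text{on the support of }\nu .
\end{equation}

\smallskip\noindent\emph{Step 2: integration along the reference flow.}
Let $\psi_t=\psi\circ\varphi^v_{-t}$, so that $\tilde X_v\psi_t=-\partial_t\psi_t$. By (b) and \eqref{e.diff},
\[
\int\phi\,\partial_V\psi_t\,d\nu=\frac d{dt}\int\phi\psi_t\,d\nu+O\Big(1+\frac{T\ell a^n}\rho\Big).
\]
The integrals $\int\phi\psi_t\,d\nu$ are bounded. Averaging over $t\in[0,\ell]$ therefore gives
\begin{equation}\label{e.avg}
\frac1\ell\int_0^\ell\!\int\phi\,\partial_V\psi_t\,d\nu\,dt=O\Big(\frac1\ell+\frac{T\ell a^n}\rho\Big).
\end{equation}
Since $D\varphi^v_{-t}=I+O(\ell)$, we have
\[
\partial_V\psi_t=(\partial_V\psi)\circ\varphi^v_{-t}+O(\ell a^n\rho^{-d-1}).
\]
Also $\rho a^{-n}\partial_V\psi$ is a $\rho$-test function. So by (a) and Lemma \ref{l.flow}, the inner integral in \eqref{e.avg} equals $\int\phi_0\,\partial_V\psi\,dx+O(T\ell a^n/\rho)$ for each $t$. Using \eqref{e.window}, we conclude that
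\begin{equation}\label{e.V}
\rho\int\phi_0\,\partial_V\psi\,dx=O\Big(\frac\rho\ell+T\ell a^n\Big)=O(T\ell a^n).
\end{equation}

\smallskip\noindent\emph{Step 3: all directions.}
By non-degeneracy, we can fix finitely many pairs $(q^i,\xi^i)$, with $|\xi^i|=1$, such that the vectors $w(q^i,\xi^i)$ form a basis of $\E^-$. Let $V_i$ be the corresponding vectors of Step 1. Given a unit vector $\bar v\in\E^-$, expand $L^n\bar v$ in this basis and apply $L^{-n}$. By \eqref{e.slow}, we get $\bar v=\sum c_iV_i$ with
\[
|c_i|\le Ce^{(-\mu+\varsigma)n}e^{(\lambda+\varsigma)n}=Ca^{-n}e^{4\varsigma n}.
\]
The choice of $\kappa$ gives $4\varsigma n\le8\kappa Q\epsilon T\le\epsilon\theta T/10$, that is, $e^{4\varsigma n}\le\ell^{-1/2}$. Hence \eqref{e.V} yields
\[
\rho\int\phi_0\,\partial_{\bar v}\psi\,dx=O(T\ell^{1/2}).
\]
By \eqref{e.thick} applied to $\partial_{\bar v}\vartheta$, and since $\delta^\theta\le\ell$, this is the proposition for $\bar v\in\E^-$.

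For $\bar v\in\E^u$, the integral of $\partial_{\bar v}\vartheta$ in the variable $z_u$ vanishes. The proposition then follows directly from \eqref{e.thick}. Finally, the hypotheses, the chart and the statement are all symmetric under $f\mapsto f^{-1}$, which exchanges $\E^-$ with $\E^+$ and $\E^u$ with $\E^s$. This gives the two remaining cases, and the general one follows by linearity. \qed

\section{Ergodicity}\label{s.erg}

\begin{proof}[Proof of Theorem \ref{tB}]
Suppose that $A$ and $M\setminus A$ both have positive volume. Fix a smooth function $\vartheta\ge0$ of integral $1$, supported in the unit ball, and let
\[
\Phi_\rho(y)=\int\phi(y+\rho z)\,\vartheta(z)\,dz .
\]
We have
\begin{align*}
\rho\,\partial_\rho\Phi_\rho(y)&=-\int\phi(y+\rho z)\operatorname{div}(z\vartheta(z))\,dz,\\
\rho\,\nabla\Phi_\rho(y)&=-\int\phi(y+\rho z)\,\nabla\vartheta(z)\,dz .
\end{align*}
By Proposition \ref{p.main}, both are $O(T\ell^{1/2})$ for $y\in\E^c$, $|y|\le\delta$ and $\rho\in[\delta^Q,\delta]$. Integrate first in $\log\rho$, over an interval of length less than $QT$, and then in $y$ at the scale $\rho=\delta$. This gives
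\begin{equation}\label{e.const}
\Phi_{\delta^Q}(y)=\Phi_\delta(0)+O(T^2\ell^{1/2})\qquad(y\in\E^c,\ |y|\le\delta).
\end{equation}
The error tends to $0$ with $\delta$.

Now let $\rho=\delta^Q$, and let $x_0$ be the point given by Lemma \ref{l.grain}. Choose a unit vector $v\in\E^s$ and $t\in[0,\delta]$ with $tv=-(x_0)_s$. Then $y=\varphi^v_t(x_0)$ lies in $\E^c$, and $|y|\le\delta$. Since $D\varphi^v_{-t}=I+O(\delta)$,
\[
\bar\vartheta_{x_0,\rho}\circ\varphi^v_{-t}=\bar\vartheta_{y,\rho}+O(\delta\rho^{-d}),
\]
and both functions are supported in $B(y,2\rho)$. By Lemma \ref{l.flow} and \eqref{e.thick}, we obtain $\Phi_{\delta^Q}(y)\ge4/5$ for small $\delta$.

The complement of $A$ is also bi-essentially saturated. The same argument gives $y'\in\E^c$ with $|y'|\le\delta$ and $\Phi_{\delta^Q}(y')\le1/5$. This contradicts \eqref{e.const}.
\end{proof}

\section{Density of stable ergodicity}\label{s.dens}

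\subsection{Making a weak point non-degenerate}
We use a form of the Keepaway Lemma of \cite{RHRHU}, and include its proof. Below, $\cW^u(z,\eta)$ is the closed ball of radius $\eta$ in the unstable leaf of $z$.

\begin{lemma}\label{l.keep}
Let $z_0$ be a non-periodic point, let $\eta$ be small enough, and let $U=B(z_0,\eta)$. Then $\cW^u(z_0,\eta/2)$, as well as every ball $\cW^u(z,5\eta)$, contains a point $q$ such that $f^j(q)\notin U$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Choose $j_0$ such that $f^{j_0}$ expands unstable leaves by at least $10$. For small $\eta$, the ball $U'=B(z_0,12\eta)$ is disjoint from $f^j(U')$ for $1\le j\le j_0$. Starting from the given ball $D_0$, we construct unstable balls $D_j\subset f(D_{j-1})$ which miss $U$.

Let $D'$ be the largest ball of radius at most $5\eta$ which is contained in $f(D_{j-1})$ and centered at the image of the center of $D_{j-1}$. If $D'$ misses $U$, put $D_j=D'$. Otherwise $D'\subset U'$. In this case $D'$ has radius $5\eta$, since a smaller ball would descend from a subset of $U'$ in at most $j_0$ steps. So $D'$ contains two balls of radius $\eta$ at distance more than $2\eta$ from each other. One of them misses $U$, and we take it as $D_j$. Any point of $\bigcap_jf^{-j}(D_j)$ has the required property.
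\end{proof}

\begin{prop}\label{p.nd}
Let $r\ge2$, and let $p$ be a $\kappa$-weak periodic point of $f\in\cPH^r(M,\omega)$. Then $f$ is a $C^r$-limit of symplectomorphisms for which $p$ is $\kappa$-weak and non-degenerate.
\end{prop}

\begin{proof}
Let $S\subset\E^-$ be the span of the vectors $w(q,\xi)$. By Lemma \ref{l.w}, small perturbations cannot decrease its dimension, and the same is true for $f^{-1}$. By induction and symmetry, it suffices to increase $\dim S$ when $S\ne\E^-$, by an arbitrarily $C^r$-small perturbation supported away from the orbit of $p$.

Choose a basis $w(q^i,\xi^i)$ of $S$, a unit vector $v\in\E^-$ orthogonal to $S$, and a unit vector $\xi\in\E^s_1$. Choose a linear Hamiltonian vector field $Y$ on $T_pM$ with $Y\xi=-v$. We work in a Darboux chart at $p$.

Take $z_0\in\cW^u_{\rm loc}(p)\setminus\{p\}$, very close to $p$ and outside the orbits of the $q^i$. The backward iterates of a compact piece of $\cW^u(p)$ converge to the orbit of $p$. So for small $\eta$, the ball $U=B(z_0,\eta)$ misses the orbit of $p$, the sets $f^{-j}(\cW^u(q^i,5\eta))$ for $j\ge0$, and the sets $f^{-j}(\cW^u(z_0,\eta/2))$ for $j\ge1$. By Lemma \ref{l.keep} and the continuity of $w$, we can move the points $q^i$ slightly, keeping a basis of $S$, so that their whole orbits miss $U$. We also get a point $q\in U\cap\cW^u_{\rm loc}(p)$ whose orbit meets $U$ only at $q$.

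Let $k_t$ be a Hamiltonian flow, compactly supported in $U$, with $k_t(q)=q$ and $Dk_t(q)=e^{tY}$. It is obtained by cutting off a quadratic Hamiltonian. Put $g=f\circ k_t$, which tends to $f$ in the $C^r$ topology as $t\to0$.

The orbits of $q$ and of the $q^i$ are unchanged. The derivative along them is unchanged too, except at $q$. Hence these points are still in the strong unstable manifold of $p$, the vectors $w(q^i,\xi^i)$ are unchanged, and $E^s_g(q)=e^{-tY}E^s_f(q)$.

Let $\Gamma_j=\Delta_g(q_j)-\Delta_f(q_j)$, where $q_j=F^{-j}(q)$. Since $\|\Delta_f(q)\|=O(|q|^\theta)$, we have $\|\Gamma_0\|=O(t)$ and
\[
\Pi^-\Gamma_0\xi=tv+O(t|q|^\theta+t^2).
\]
By \eqref{e.G}, $\Gamma_{j+1}=(\cA+O(|q|b^j))\Gamma_j$, so $\|\Gamma_j\|=O(ta^j)$. The increments of the sequence $L^j\Pi^-\Gamma_jL^{-j}\xi$ are therefore $O(t|q|a^j)$. Passing to the limit,
\[
w_g(q,\xi)-w_f(q,\xi)=tv+O(t|q|^\theta+t^2).
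\]
Now $w_f(q,\xi)\in S$. So if $z_0$ is close enough to $p$ and $t>0$ is small, then $w_g(q,\xi)\notin S$.
\end{proof}

\subsection{Creating weak periodic points}
For $f\in\cPH^1(M,\omega)$, let $c(f)$ be the least dimension of the center of a partially hyperbolic splitting of $f$. This function is upper semicontinuous, hence locally constant on an open and dense set. We use the following theorem of Catalan and Horita, which extends work of Newhouse \cite{N}, Horita and Tahzibi \cite{HT}, and Saghin and Xia \cite{SX}.

\begin{theorem}[\cite{CH}]\label{t.ell}
Let $\cV\subset\cPH^1(M,\omega)$ be an open set on which $c(\cdot)$ is equal to a constant $c>0$. Then the maps having a periodic point with $c$ simple non-real eigenvalues of modulus one are dense in $\cV$.
\end{theorem}

We also use the symplectic version of Franks' lemma, obtained by cutting off a generating function (see \cite{HT,ABW}). By a $C^1$-small perturbation supported near one point of a periodic orbit, the return map can be made linear in a Darboux chart near that point. Its linear part can be any symplectic map close enough to the original derivative.

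\begin{prop}\label{p.weak}
Let $\cV$ be as in Theorem \ref{t.ell}, and use the splittings with center of dimension $c$. For every $\kappa\in(0,1/100)$, the maps having a $\kappa$-weak periodic point are dense in $\cV$.
\end{prop}

\begin{proof}
Start with a periodic point $p$ given by Theorem \ref{t.ell}. Its center is a sum of symplectic planes on which the derivative of the return map acts by rotations. By Franks' lemma, we may assume that the return map is linear near $p$, and that its restriction to the center has finite order. Every point $p'$ of the center subspace close to $p$ is then periodic. For $p'$ outside a finite union of proper subspaces, the derivative of its return map is the identity on the center.

This derivative is symplectic. So its restriction to $E^s(p')$ and the inverse of its restriction to $E^u(p')$ have the same spectral radius $e^{-\lambda}$. Apply Franks' lemma at $p'$, leaving the strong part unchanged, to replace the identity by $\operatorname{diag}(e^{-\mu},e^{\mu})$ on each of $c/2$ complementary symplectic planes of the center. For small $\mu>0$, the perturbation is small and $p'$ is $\kappa$-weak.
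\end{proof}

\subsection{Proof of Theorem \ref{tA}}
Let $\cO$ be the set of maps $f\in\cPH^1(M,\omega)$ which are Anosov, or which have the following property for some splitting. There are constants $\theta,\varepsilon_0$ as in \S\ref{s.hol} and an integer $k$ such that all symplectomorphisms $C^1$-close to $f$ are $k$-accessible, and $f$ has a $\kappa(\theta,k)$-weak periodic point. This set is $C^1$-open.

To see that it is dense, take a non-empty open set $\cV\subset\cPH^1(M,\omega)$. We shrink it several times. First we make $c(\cdot)$ constant on $\cV$. If this constant is $0$, then $\cV\subset\cO$. Otherwise we fix a splitting with minimal center, and constants $\theta,\varepsilon_0$ valid on $\cV$. Stable accessibility is $C^1$-dense among partially hyperbolic symplectomorphisms \cite{DW}, so we may assume that all maps in $\cV$ are accessible. By Lemma \ref{l.k} and Baire's theorem, we may further assume that they are all $k$-accessible for the same $k$. Only now do we fix $\kappa=\kappa(\theta,k)$. Proposition \ref{p.weak} provides a map of $\cV$ with a $\kappa$-weak periodic point, and this map belongs to $\cO$.

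Let $f\in\cO$ be of class $C^r$, with $r\ge2$. If $f$ is Anosov, then all $C^2$ symplectomorphisms $C^1$-close to it have the K-property \cite{A}. Otherwise, Proposition \ref{p.nd} gives a symplectomorphism $g$, arbitrarily $C^r$-close to $f$, for which the weak point is non-degenerate. Fix $R>0$. By Lemma \ref{l.w}, every $C^2$ symplectomorphism of $C^2$ norm at most $R$ which is sufficiently $C^1$-close to $g$ has a non-degenerate $\kappa$-weak point. It is also $k$-accessible, so it has the K-property by Theorem \ref{tB}. In particular $g$ is stably ergodic.

Finally, $C^\infty$ symplectomorphisms are $C^1$-dense among $C^1$ symplectomorphisms \cite{Z}. Hence the $C^r$ maps in $\cO$ are $C^1$-dense in $\cPH^r(M,\omega)$, and so are the stably ergodic ones. \qed

\end{document}
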